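\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ptheorem}{Theorem}[subsection]
\newtheorem{plemma}[ptheorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rto}{\dashrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{The Iitaka--Severi theorem for open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

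\begin{abstract}
We prove that a smooth quasi-projective variety dominates only finitely many varieties of log general type, up to birational equivalence. If the source is of log general type then their number is bounded in terms of its dimension and volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We extend the finiteness theorem of Severi and Iitaka from complete varieties to open varieties:

\begin{theorem}\label{t_main}
Let $U$ be a smooth quasi-projective variety over $\C$.

As $f\colon U\to V$ ranges over all dominant morphisms to smooth quasi-projective varieties of log general type, of any dimension, the subfield $f^*\C(V)\subset\C(U)$ takes only finitely many values.
\end{theorem}

The proof allows the target to be singular and to carry a fractional boundary. We write $a(Q,Y,\Gamma)$ for the log discrepancy of a divisor $Q$.

\begin{definition}\label{d_quotient}
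Let $U$ be a smooth quasi-projective variety and let $(Y,\Gamma)$ be a projective log canonical pair of positive dimension. A dominant rational map $f\colon U\rto Y$ is \textbf{logarithmic} if
\[
e\cdot a(Q,Y,\Gamma)\geq 1
\]
whenever $P$ is a prime divisor on $U$ and $\ord_P$ restricts to $e\cdot\ord_Q$ on $\C(Y)$, with $e>0$.

If in addition $K_Y+\Gamma$ is big, we call the subfield $f^*\C(Y)$ a \textbf{quotient of general type} of $U$. The number of such subfields is denoted $q(U)$.
\end{definition}

Dominant morphisms to open varieties are logarithmic, and so are Campana's orbifold morphisms, see \eqref{l_orbifold}. The number of quotients is controlled by the volume:

\begin{theorem}\label{t_volume}
Fix a positive integer $n$, a real number $v>0$ and a DCC set $I\subset[0,1]$.

Then there is a constant $N$ such that $q(X_{\mathrm{reg}}\setminus\Supp\Delta)\leq N$ whenever
\begin{enumerate}
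\item $(X,\Delta)$ is a projective log canonical pair of dimension $n$,
\item $I$ contains the coefficients of $\Delta$, and
\item $0<\vol(X,K_X+\Delta)\leq v$.
\end{enumerate}
\end{theorem}

Both \eqref{t_main} and \eqref{t_volume} are deduced from a statement about families, in which the fibres may have any Kodaira dimension:

\begin{theorem}\label{t_family}
Let $(X,D)$ be log smooth over a variety $T$, where $D$ is reduced.

Then there is a constant $N$ such that $q(X_t\setminus D_t)\leq N$ for every closed point $t\in T$.
\end{theorem}

Unlike in the complete case, a single quotient may carry infinitely many log canonical models dominated by $U$; an example is given below. Finiteness is restored by fixing the volume of the target:

\begin{theorem}\label{t_targets}
Fix a smooth quasi-projective variety $U$, a rational number $d>0$ and a DCC set $I\subset[0,1]\cap\Q$.

Then, up to isomorphism of the target pair, there are only finitely many logarithmic maps $f\colon U\rto(Y,\Gamma)$ such that $I$ contains the coefficients of $\Gamma$ and $K_Y+\Gamma$ is ample of volume $d$.
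\end{theorem}

These results have consequences for local systems. Given a representation $\rho\colon\pi_1(U)\to\GL_r(\C)$, call a subvariety of $U$ \emph{$\rho$-finite} if the fundamental group of its normalisation has finite image under $\rho$. Let $L_\rho\subset\C(U)$ be the field of functions which are constant on every $\rho$-finite subvariety through a very general point. This is the function field of the Shafarevich variety of $\rho$, cf. \cite{Kollar95}.

\begin{corollary}\label{c_local}
Let $U$ be a smooth quasi-projective variety. Let $\rho$ range over the representations of $\pi_1(U)$, of all ranks, such that the identity component of the Zariski closure of the image is semisimple.

Then $L_\rho$ takes at most $q(U)+1$ values.
\end{corollary}

\begin{corollary}\label{c_period}
Let $U$ be a smooth quasi-projective variety. To each polarised variation of integral Hodge structure on $U$, of any rank and weight, attach the field of rational functions which are constant on the irreducible components of the very general fibres of the period map.

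Then at most $q(U)+1$ fields arise in this way.
\end{corollary}

Semisimplicity cannot be omitted from \eqref{c_local}. Rank one local systems on $(\C^*)^2$ realise each of the infinitely many fields $\C(x^ay^b)$, where $a$ and $b$ are coprime.

De Franchis and Severi proved that a curve dominates only finitely many curves of genus at least two. Kobayashi and Ochiai \cite{KO75} showed that there are only finitely many dominant rational maps to a fixed variety of general type, and Iitaka conjectured that the target may be allowed to vary. Maehara \cite{Maehara83} reduced this conjecture to a uniform bound for the pluricanonical maps of the targets. That bound was obtained by Hacon and M\textsuperscript{c}Kernan, Takayama and Tsuji, see \cite{HM06} and \cite{Takayama06}. Estimates for the number of maps between complete varieties are studied in \cite{BD97} and \cite{GP09}.

For open varieties and orbifolds there are results in two directions. When the target is fixed, finiteness is due to Tsushima \cite{Tsushima79} for open varieties, to Campana \cite{Campana05} for orbifold curves, and to Bartsch and Javanpeykar \cite{BJ24} for orbifold pairs of any dimension. When the target is a hyperbolic orbifold curve which is allowed to vary, the finiteness of fibrations goes back to Arapura \cite{Arapura97}, Delzant \cite{Delzant08}, and Corlette and Simpson \cite{CS08}. The recent paper \cite{LL26} treats a different finiteness question, about the log canonical models of one variety as the boundary varies. We know of no earlier result in which an open target of dimension at least two varies.

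Here is an outline of the argument. As in Maehara's work, we show that the quotients form a bounded family and that each of them is rigid. There are two new issues: the boundary of the target is not given in advance, and the pairs in \eqref{t_volume} do not form a bounded family.

We handle the first issue by forgetting the target and keeping only the subfield $L\subset\C(U)$. Let $p$ be its transcendence degree. Consider the pluricanonical forms of $L$ which are regular on $U$ and have logarithmic poles at infinity. We show in \eqref{l_base} that they form the log canonical ring of a log smooth pair with standard coefficients, which is a version of Campana's orbifold base \cite{Campana04}. For instance, if $U=\mathbb{A}^1\setminus\{\pm1\}$ and $L=\C(x^2)$, this pair is $\PP^1$ with the boundary $\frac12[0]+[1]+[\infty]$. By \cite{HMX14}, a quotient of general type is then generated by ratios of forms of a degree $m$ which depends only on $p$. These forms lie in one finite dimensional space $H$ of logarithmic tensors on $U$.

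Now suppose that $L$ moves in a family over a curve $C$. We apply the same construction to $U\times C$, after completing $C$. It produces a boundary on the total space of the targets, including the right vertical part, whose relative log pluricanonical forms make up a subbundle of a trivial bundle on $C$. This subbundle is weakly positive, hence constant, and so $L$ does not move, \eqref{p_rigid}. Since the definition of a quotient is constructible in terms of $H$, \eqref{t_family} follows.

For the second issue, note that $q(U)$ can only increase when a divisor is removed from $U$. It is therefore enough that the pairs in \eqref{t_volume} are log birationally bounded.

Finally we explain why the volume is fixed in \eqref{t_targets}, using an example from the introduction of \cite{HMX18}. Let $U$ be the complement of four general lines in $\PP^2$. Let $S\to\PP^2$ be the weighted blow up of the intersection point of two of the lines, with coprime weights $a,b\geq2$, and let $\Gamma$ be the strict transform of the four lines. Then $(S,\Gamma)$ is log canonical, and $K_S+\Gamma$ is ample of volume $1-1/ab$. The variety $V=S\setminus\Gamma$ is smooth and contains $U$. So $U$ dominates infinitely many varieties of log general type, no two of which are properly birational, although they share one function field. In general, all the targets with a given function field come from blowing up strata of one log smooth pair. The fixed volume lemmas of \cite{HMX18} then show that a single blow up serves for all of the targets of volume $d$.

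The constants in \eqref{t_volume} and \eqref{t_family} come from a Noetherian argument, and we do not make them explicit.

\section{Preliminaries}

\subsection{Notation and conventions}

We work over $\C$ and varieties are irreducible. Our reference for singularities of pairs is \cite{KM98}. For an $\R$-divisor $D$, $H^0(X,D)$ means $H^0(X,\OO_X(\lfloor D\rfloor))$. A DCC set is one with no infinite strictly decreasing sequence. The \emph{standard coefficients} are $1$ and the numbers $1-1/e$, where $e$ is a positive integer.

A pair $(X,D)$ is \emph{log smooth over} $T$ if $X\to T$ is smooth and projective with irreducible fibres and $D$ has simple normal crossings relative to $T$. A \emph{log smooth compactification} of $U$ is a projective log smooth pair $(X,D)$, with $D$ reduced, such that $U=X\setminus D$.

All fields are finitely generated over $\C$. A \emph{divisor of} a field $K$ is a prime divisor on some normal model of $K$, identified with its valuation. Let $L\subset K$ be a subfield and let $P$ be a divisor of $K$. If $\ord_P$ is trivial on $L$, we say that $P$ is \emph{horizontal}. Otherwise Abhyankar's inequality and \cite[2.45]{KM98} show that $\ord_P|_L=e\cdot\ord_Q$ for a divisor $Q$ of $L$ and a positive integer $e$. We then say that $P$ \emph{lies over $Q$ with multiplicity $e$}. Every divisor of $L$ has a divisor of $K$ lying over it.

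\subsection{Logarithmic tensors}

Let $P$ be a divisor of $K$, with local equation $x$. Let $\Omega^p_P\subset\Omega^p_P(\log P)$ be the modules of regular and of logarithmic $p$-forms at the generic point of $P$. For a non-zero tensor $\tau\in(\Omega^p_K)^{\otimes m}$ put
\[
\lambda_P(\tau)=\max\{\,k\in\mathbb{Z}\mid \tau\in x^k\,\Omega^p_P(\log P)^{\otimes m}\,\}.
\]

Let $(X,D)$ be a log smooth compactification of $U$ and set
\[
T^{p,m}(U)=H^0(X,\Omega^p_X(\log D)^{\otimes m}).
\]
Logarithmic forms pull back to logarithmic forms. So a section $\tau$ of $\Omega^p_X(\log D)^{\otimes m}$ over an open subset of $X$ has $\lambda_P(\tau)\geq0$ for every divisor $P$ whose centre meets that subset. In particular $T^{p,m}(U)$ consists of the tensors which are regular at each prime divisor on $U$ and satisfy $\lambda_P\geq0$ for every divisor $P$ of $\C(U)$. It is therefore independent of the compactification.

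If $L\subset\C(U)$ has transcendence degree $p\geq1$, then $\Omega^p_L$ is a line over $L$, contained in $\Omega^p_{\C(U)}$. We define a graded ring $R(U,L)$ by
\[
R_m(U,L)=T^{p,m}(U)\cap(\Omega^p_L)^{\otimes m}.
\]

If $(Y,\Gamma)$ is a log pair with function field $L$, we view $H^0(Y,m(K_Y+\Gamma))$ as a subspace of $(\Omega^p_L)^{\otimes m}$, and we write $R(Y,\Gamma)$ for the sum of these spaces. A non-zero form $\omega$ belongs to $H^0(Y,m(K_Y+\Gamma))$ if and only if
\begin{equation}\label{e_disc}
\lambda_Q(\omega)\geq m\cdot a(Q,Y,\Gamma)
\end{equation}
for every prime divisor $Q$ on $Y$. In this case, pulling back the effective $\R$-Cartier divisor $\divv(\omega)+m\Gamma$ shows that \eqref{e_disc} holds for every divisor $Q$ with a centre on $Y$. Equality holds if the centre is not contained in the support of $\divv(\omega)+m\Gamma$.

\begin{plemma}\label{l_local}
Let $L\subset K$ have transcendence degree $p\geq1$, let $\omega\in(\Omega^p_L)^{\otimes m}$ be non-zero, and let $P$ be a divisor of $K$.
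\begin{enumerate}
\item If $P$ is horizontal then $\omega$ is regular at $P$.
\item If $P$ lies over $Q$ with multiplicity $e$ then $\lambda_P(\omega)=e\lambda_Q(\omega)$, and $\omega$ is regular at $P$ if and only if $\lambda_P(\omega)\geq m$.
\end{enumerate}
\end{plemma}
\begin{proof}
In case (1), $L$ is contained in the local ring of $P$, and the claim follows.

In case (2), let $y_1$ be a local equation of $Q$. Choose $y_2,\dots,y_p$ in the local ring of $Q$ whose residues are algebraically independent. Then
\[
\eta=\frac{dy_1}{y_1}\wedge dy_2\wedge\dots\wedge dy_p
\]
generates $\Omega^p_Q(\log Q)$, so that $\omega=h\eta^{\otimes m}$ with $h\in L$ and $\ord_Q(h)=\lambda_Q(\omega)$.

Let $x$ be a local equation of $P$. As $y_1$ is a unit times $x^e$, the form $\eta$ belongs to $\Omega^p_P(\log P)$. Its residue along $P$ is $e\,dy_2\wedge\dots\wedge dy_p$, which is non-zero as we are in characteristic zero. Hence $\eta$ is not divisible by $x$ in $\Omega^p_P(\log P)$, and $x\eta$ is an element of $\Omega^p_P$ which is not divisible by $x$ in $\Omega^p_P$. Both modules are free over a discrete valuation ring, so the same is true of the $m$th tensor powers. Thus $\lambda_P(\omega)=\ord_P(h)=e\ord_Q(h)$, and $\omega$ is regular at $P$ exactly when $\ord_P(h)\geq m$.
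\end{proof}

\begin{plemma}\label{l_pull}
If $f\colon U\rto(Y,\Gamma)$ is logarithmic and $L=f^*\C(Y)$, then $R(Y,\Gamma)\subset R(U,L)$.
\end{plemma}
\begin{proof}
Let $\omega\in H^0(Y,m(K_Y+\Gamma))$ be non-zero and let $P$ be a divisor of $\C(U)$. If $P$ is horizontal then $\omega$ is regular at $P$. Otherwise \eqref{l_local} and \eqref{e_disc} give
\[
\lambda_P(\omega)\geq m\cdot e\cdot a(Q,Y,\Gamma)\geq0.
\]
If $P$ is a divisor on $U$ then the middle term is at least $m$, so that $\omega$ is regular at $P$.
\end{proof}

\begin{plemma}\label{l_orbifold}
Let $(Y,\Gamma=\sum\gamma_i\Gamma_i)$ be a projective log smooth pair with $0<\gamma_i\leq1$, and let $f\colon U\to Y$ be a dominant morphism. Suppose that
\[
(1-\gamma_i)\mult_Pf^*\Gamma_i\geq1
\]
for every $i$ and every component $P$ of $f^*\Gamma_i$.

Then $f$ is logarithmic. In particular this holds if $f(U)\subset Y\setminus\Supp\Gamma$.
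\end{plemma}
\begin{proof}
Suppose that $P\subset U$ lies over $Q$ with multiplicity $e$. Then
\[
e\cdot a(Q,Y,\Gamma)=e\cdot a(Q,Y,\lceil\Gamma\rceil)+\sum_i(1-\gamma_i)\mult_Pf^*\Gamma_i,
\]
and every term is non-negative. If $P$ is a component of some $f^*\Gamma_i$ then the sum is at least one. If not, the centre of $Q$ is not contained in $\Supp\Gamma$, and so $a(Q,Y,\Gamma)=a(Q,Y,0)\geq1$.
\end{proof}

\subsection{Subfields}

\begin{plemma}\label{l_fibres}
Let $g\colon O\to\mathbb{A}^r$ be a morphism from a variety and let $h$ be a regular function on $O$. Let $\operatorname{Bad}(g,h)$ be the set of $x\in O$ for which there is a point $y\in O$ with $g(y)=g(x)$ and $h(y)\neq h(x)$.

Then $h\in\C(g_1,\dots,g_r)$ if and only if $\operatorname{Bad}(g,h)$ is not dense. If $O$, $g$ and $h$ vary in an algebraic family, with $O$ irreducible, then this condition defines a constructible subset of the base.
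\end{plemma}
\begin{proof}
If $h=A(g)/B(g)$ then $B(g)$ vanishes on $\operatorname{Bad}(g,h)$. Conversely, suppose that $h\notin\C(g)$. Then the projection from the closure of $(g,h)(O)$ to the closure of $g(O)$ is not birational. In characteristic zero, its general fibre therefore contains at least two points of $(g,h)(O)$, and so $\operatorname{Bad}(g,h)$ is dense.

In a family, the sets $\operatorname{Bad}(g,h)$ are the fibres of a constructible set, by Chevalley's theorem. The locus where such a fibre is dense is constructible.
\end{proof}

\subsection{Volumes}

We quote three results of Hacon, M\textsuperscript{c}Kernan and Xu.

\begin{ptheorem}\label{t_hmx}
Fix $n$ and a DCC set $I\subset[0,1]$. Let $\mathfrak{D}$ be the set of $n$-dimensional projective log canonical pairs $(X,\Delta)$ with coefficients in $I$ such that $K_X+\Delta$ is big.
\begin{enumerate}
\item There is a positive integer $m$ such that $H^0(X,m(K_X+\Delta))$ defines a birational map for all $(X,\Delta)\in\mathfrak{D}$.
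\item For each $v>0$ there are finitely many pairs $(Z,B)$, each log smooth over a variety $T$ and with $B$ reduced, with the following property. If $(X,\Delta)\in\mathfrak{D}$ has volume at most $v$, then for one of these pairs there are a closed point $t\in T$ and a birational map $\phi\colon Z_t\rto X$ such that $B_t$ contains the strict transform of $\Supp\Delta$ and every $\phi$-exceptional divisor.
\end{enumerate}
\end{ptheorem}
\begin{proof}
(1) is \cite[1.3]{HMX14}. Together with \cite[2.3.4 and 3.1]{HMX13}, it gives log birational boundedness. We obtain (2) by resolving the bounding family, adding the exceptional divisors to $B$ and stratifying the base, as in the proof of \cite[7.2]{HMX18}.
\end{proof}

\begin{plemma}[{\cite[7.1]{HMX18}}]\label{l_onemodel}
Fix $d>0$, a DCC set $I\subset[0,1]$ and a projective log smooth pair $(Z,B)$. Then there is a sequence $Z'\to Z$ of blow ups of strata of $B$ with the following property.

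Let $\mu\colon Z_1\to Z$ be a sequence of blow ups of strata of $B$. Let $(Z_1,\Delta_1)$ be a log smooth pair with coefficients in $I$, such that $\mu_*\Delta_1\leq B$ and $\vol(Z_1,K_{Z_1}+\Delta_1)=d$. If $\Theta$ is the sum of the strict transform of $\Delta_1$ on $Z'$ and the exceptional divisors of $Z'\rto Z_1$, then $\vol(Z',K_{Z'}+\Theta)=d$.
\end{plemma}

\begin{plemma}[{\cite[2.2.2]{HMX18}}]\label{l_same}
Let $(W,\Delta)$ and $(Z,\Theta)$ be projective log canonical pairs, and let $\mu\colon W\to Z$ be a birational morphism with $\mu_*\Delta\leq\Theta$. Assume that $K_W+\Delta$ is big, that $(W,\Delta)$ has a log canonical model $Y$, and that $K_W+\Delta$ and $K_Z+\Theta$ have the same volume.

Then $Z\rto Y$ is the log canonical model of $(Z,\Theta)$.
\end{plemma}

\subsection{Weak positivity}

\begin{ptheorem}\label{t_positive}
Let $(Y,\Gamma)$ be a projective log canonical pair, let $\pi\colon Y\to C$ be a surjective morphism to a smooth projective curve, and let $k$ be a positive integer such that $k(K_Y+\Gamma)$ is Cartier.

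Then the vector bundle $\pi_*\OO_Y(k(K_Y+\Gamma))\otimes\omega_C^{-k}$ is weakly positive. In particular its degree is non-negative.
\end{ptheorem}
\begin{proof}
See \cite[1.1]{Fujino17}, and also \cite[4.13]{Campana04}.
\end{proof}

\section{The orbifold base}

The next lemma will be used with $T$ a point and with $T$ a curve. A subscript $V$ denotes the inverse image of an open subset $V\subset T$.

\begin{lemma}\label{l_base}
Let $(X,D)$ be a log smooth compactification of $U$ and let $L\subset\C(U)$ have transcendence degree $p\geq1$. Let $X\to T$ be a surjective morphism to a projective variety such that $\C(T)\subset L$.

Then there are a projective log smooth pair $(Y,\Gamma)$ with function field $L$ and a morphism $Y\to T$ inducing the inclusion $\C(T)\subset L$, such that
\begin{enumerate}
\item the coefficients of $\Gamma$ are standard,
\item $U\rto(Y,\Gamma)$ is logarithmic, and
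\item for every $m>0$ and every non-empty open subset $V\subset T$,
\[
H^0(Y_V,m(K_Y+\Gamma))=H^0(X_V,\Omega^p_X(\log D)^{\otimes m})\cap(\Omega^p_L)^{\otimes m}.
\]
\end{enumerate}
In particular $R(Y,\Gamma)=R(U,L)$.
\end{lemma}
\begin{proof}
For each divisor $Q$ of $L$ define $\gamma_Q$ as follows. If no prime divisor on $U$ lies over $Q$, put $\gamma_Q=1$. Otherwise put $\gamma_Q=1-1/e$, where $e$ is the least multiplicity with which a prime divisor on $U$ lies over $Q$.

Let $Y_0$ be a smooth projective model of $L$ which admits a morphism to $T$. Let $U_0\subset U$ be a dense open subset on which $f\colon U\rto Y_0$ is a smooth morphism. A prime divisor which meets $U_0$ is either horizontal or lies over a divisor on $Y_0$. Only finitely many prime divisors on $U$ miss $U_0$. So there is a smooth projective model $Y_1\to Y_0$ such that every prime divisor on $U$ is either horizontal or lies over a divisor on $Y_1$.

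If a prime divisor $Q\subset Y_0$ meets the open set $f(U_0)$, then its pullback to $U_0$ is reduced and non-empty, so that $\gamma_Q=0$. Hence $\Gamma_1=\sum_{Q\subset Y_1}\gamma_QQ$ is a finite sum. Let $Y\to Y_1$ be a log resolution of $(Y_1,\Gamma_1)$ and let $\Gamma=\sum_{Q\subset Y}\gamma_QQ$. This is the strict transform of $\Gamma_1$ plus the reduced exceptional divisor. So $(Y,\Gamma)$ is log smooth, and (1) and (2) hold by construction.

We turn to (3). If $P$ lies over $Q$ then they have the same centre on $T$. Thus the centre of $P$ meets $X_V$ if and only if the centre of $Q$ meets $Y_V$.

Let $\omega\neq0$ belong to the left hand side, and let $P$ be a prime divisor on $X_V$. If $P$ is horizontal then $\omega$ is regular at $P$. If $P$ lies over $Q$ with multiplicity $e$, then
\[
\lambda_P(\omega)=e\lambda_Q(\omega)\geq m\cdot e\cdot a(Q,Y,\Gamma)\geq0.
\]
If moreover $P$ is not a component of $D$, then $\lambda_P(\omega)\geq m$ by (2), so that $\omega$ is regular at $P$ by \eqref{l_local}. Hence $\omega$ belongs to the right hand side.

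Conversely, let $\omega\neq0$ belong to the right hand side, and let $Q$ be a prime divisor on $Y_V$. Pick any divisor $P$ of $\C(U)$ lying over $Q$. Then $\lambda_P(\omega)\geq0$, and so $\lambda_Q(\omega)\geq0$. If $\gamma_Q=1-1/e$ then we may choose $P$ to be a divisor on $U$, with multiplicity $e$. As $\omega$ is regular at $P$, \eqref{l_local} gives $\lambda_Q(\omega)\geq m/e$. In both cases $\lambda_Q(\omega)\geq m(1-\gamma_Q)$, and so $\omega$ belongs to the left hand side.
\end{proof}

\begin{corollary}\label{c_criterion}
For each $p\geq1$ there is a positive integer $m_p$ with the following property. If $U$ is a smooth quasi-projective variety and $L\subset\C(U)$ has transcendence degree $p$, then the following are equivalent:
\begin{enumerate}
\item $L$ is a quotient of general type of $U$,
\item $R(U,L)$ has transcendence degree $p+1$,
\item there are $\omega_0,\dots,\omega_{p+1}\in R_{m_p}(U,L)$, with $\omega_0\neq0$, such that the ratios $\omega_i/\omega_0$ generate $L$.
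\end{enumerate}
\end{corollary}
\begin{proof}
Let $m_p$ be the integer given by (1) of \eqref{t_hmx} for dimension $p$ and the set of standard coefficients.

(1) implies (2) by \eqref{l_pull}, and it is clear that (3) implies (2). Assume (2) and let $(Y,\Gamma)$ be the pair given by \eqref{l_base}, with $T$ a point. Then $K_Y+\Gamma$ is big, which gives (1). Moreover $R_{m_p}(U,L)=H^0(Y,m_p(K_Y+\Gamma))$ defines a birational map. A general linear projection to $\PP^{p+1}$ is birational on the image, so $p+2$ general elements of this space satisfy (3).
\end{proof}

\section{Rigidity of quotients}

Throughout this section we fix $p\geq1$ and put $m=m_p$.

\begin{definition}\label{d_admissible}
A tuple $w=(\omega_0,\dots,\omega_{p+1})$ of elements of $T^{p,m}(U)$ is \textbf{admissible} if
\begin{enumerate}
\item $\omega_0\neq0$ and $\omega_i=g_i\omega_0$ for some $g_i\in\C(U)$,
\item the field $L_w=\C(g_1,\dots,g_{p+1})$ has transcendence degree $p$, and
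\item $\omega_0\in(\Omega^p_{L_w})^{\otimes m}$.
\end{enumerate}
\end{definition}

By \eqref{c_criterion}, the fields $L_w$ are exactly the quotients of general type of $U$ of transcendence degree $p$.

Condition (2) says that the differentials $dg_i$ span a space of dimension $p$ over $\C(U)$. Let $\eta\neq0$ be the wedge product of $p$ of them. Then (3) says that $\omega_0=h\eta^{\otimes m}$ for a function $h\in L_w$.

\begin{proposition}\label{p_rigid}
Let $C^\circ$ be a smooth curve and let $w\colon C^\circ\to T^{p,m}(U)^{p+2}$ be a morphism such that $w(s)$ is admissible for every closed point $s$.

Then $L_{w(s)}$ is the same field for all but finitely many $s$.
\end{proposition}
\begin{proof}
Let $C$ be the smooth completion of $C^\circ$, and let $(X,D)$ be a log smooth compactification of $U$. Put
\[
X^+=X\times C,\qquad D^+=D\times C,\qquad F=\C(C),\qquad K^+=\C(X^+).
\]
The components of $w$ are elements
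\[
\omega_i\in T^{p,m}(U)\otimes_\C F\subset(\Omega^p_{K^+/F})^{\otimes m}.
\]
They are proportional on every slice $X\times\{s\}$, and so $\omega_i=g_i\omega_0$ with $g_i\in K^+$. Let $L^+=F(g_1,\dots,g_{p+1})$.

We first check that $w$ is admissible over $F$. The relative differentials $dg_i\in\Omega^1_{K^+/F}$ have rank $p$, since this is so on the general slice. Thus $L^+$ has transcendence degree $p$ over $F$. Let $\eta\neq0$ be the wedge product of $p$ of these differentials. On the general slice $\omega_0$ is proportional to $\eta^{\otimes m}$, so that $\omega_0=h\eta^{\otimes m}$ with $h\in K^+$. Let $O\subset X^+$ be a dense open subset, lying over an affine open subset of $C^\circ$, on which $h$ and the $g_i$ are regular. Consider the map given by the $g_i$ and the projection to $C$, and the corresponding constructible subset $\operatorname{Bad}\subset O$ of \eqref{l_fibres}. For general $s$ the restriction of $h$ belongs to $L_{w(s)}$, so $\operatorname{Bad}$ is not dense in the slice over $s$. Hence it is not dense in $O$, and $h\in L^+$. We conclude that
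\begin{equation}\label{e_generic}
\omega_i\in(\Omega^p_{L^+/F})^{\otimes m}\qquad\text{for all } i.
\end{equation}

Apply \eqref{l_base} to the pair $(X^+,D^+)$, the projection $X^+\to C$, and the field $L^+$, which has transcendence degree $p+1$ over $\C$. We obtain a log smooth pair $(Y,\Gamma)$ and a morphism $\pi\colon Y\to C$. Choose $l\geq1$ such that $k\Gamma$ is integral, where $k=lm$, and set
\[
\mathcal{W}=\pi_*\OO_Y(k(K_Y+\Gamma))\otimes\omega_C^{-k}\qquad\text{and}\qquad H=T^{p,k}(U).
\]

Omitting pullbacks from the notation, we have
\[
\Omega^{p+1}_{X^+}(\log D^+)=\Omega^{p+1}_X(\log D)\oplus\big(\Omega^p_X(\log D)\otimes\omega_C\big).
\]
If $t\in F$ is not constant, then wedging with $dt$ identifies $\Omega^p_{L^+/F}$ with $\Omega^{p+1}_{L^+}$. In particular $\Omega^{p+1}_{L^+}$ lies in the second summand. The direct image on $C$ of the $k$th tensor power of this summand is $H\otimes\omega_C^k$. So (3) of \eqref{l_base} identifies $\mathcal{W}$ with the subsheaf of $H\otimes\OO_C$ whose sections are those which lie in
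\[
\mathcal{W}_F=(H\otimes_\C F)\cap(\Omega^p_{L^+/F})^{\otimes k}
\]
at the generic point. This subsheaf is saturated, and so it is a subbundle. By \eqref{e_generic}, $\mathcal{W}_F$ contains the tensors $\omega_0^{\otimes(l-1)}\otimes\omega_i$.

The subbundle $\mathcal{W}$ defines a morphism from $C$ to a Grassmannian of subspaces of $H$, under which the Pl\"ucker line bundle pulls back to $(\det\mathcal{W})^{-1}$. As $\deg\mathcal{W}\geq0$ by \eqref{t_positive}, this morphism is constant. Thus
\[
\mathcal{W}=H_0\otimes\OO_C
\]
for a non-zero subspace $H_0\subset H$.

The elements of $H_0$ all lie on the line $(\Omega^p_{L^+/F})^{\otimes k}$, so their ratios belong to $L^+$. They are tensors on $X$, so their ratios also belong to $\C(U)$. Let $z_1,\dots,z_r$ be the ratios of a basis of $H_0$ to its first element, and let $L_0=\C(z_1,\dots,z_r)\subset\C(U)$. Each
\[
g_i=\frac{\omega_0^{\otimes(l-1)}\otimes\omega_i}{\omega_0^{\otimes l}}
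\]
is a ratio of two elements of $H_0\otimes F$. Therefore
\[
F(g_1,\dots,g_{p+1})=F(z_1,\dots,z_r).
\]
Write each $g_i$ as a rational function of the $z_j$, and each $z_j$ as a rational function of the $g_i$, with coefficients in $F$. For all but finitely many $s$, the coefficients are regular at $s$ and no denominator vanishes identically on $X\times\{s\}$. Restricting to this slice gives $L_{w(s)}=L_0$.
\end{proof}

\section{Finiteness in families}

\begin{lemma}\label{l_constructible}
Let $(X,D)$ be log smooth over $T$, with $D$ reduced, and let $U_t=X_t\setminus D_t$. Fix $p$ and put $m=m_p$. Suppose that the direct image of $\Omega^p_{X/T}(\log D)^{\otimes m}$ on $T$ is free, equal to $H\otimes\OO_T$, and commutes with base change.

Then the set $\mathcal{A}\subset T\times H^{p+2}$ of points $(t,w)$ such that $w$ is admissible for $U_t$ is constructible. So is the set $\mathcal{E}\subset\mathcal{A}\times_T\mathcal{A}$ of triples $(t,w,w')$ such that $L_w=L_{w'}$.
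\end{lemma}
\begin{proof}
Let $S\subset T\times H^{p+2}$ be irreducible and locally closed. By Noetherian induction, it is enough to show that $\mathcal{A}\cap S$ is constructible after replacing $S$ by a dense open subset.

The vanishing of $\omega_0$ on a fibre, and the proportionality of the $\omega_i$ on a fibre, are closed conditions. So we may assume that (1) of \eqref{d_admissible} holds at every point of $S$, since otherwise it fails on a dense open subset. Then the $g_i$ are regular on an open subset $O\subset X\times_TS$ which meets every fibre. Shrinking $S$, we may assume that the generic rank of the differentials $dg_i$ is the same on every fibre. We may assume that this rank is $p$, and that one wedge product $\eta$ of $p$ of the $dg_i$ is non-zero on every fibre.

Proportionality of $\omega_0$ and $\eta^{\otimes m}$ is again a closed condition. So we may assume that $\omega_0=h\eta^{\otimes m}$, with $h$ regular on $O$ after shrinking $O$ and $S$. What remains is the condition $h\in\C(g_1,\dots,g_{p+1})$, and this is constructible by \eqref{l_fibres}.

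For $\mathcal{E}$, argue in the same way over an irreducible locally closed subset of $\mathcal{A}\times_T\mathcal{A}$. The equality $L_w=L_{w'}$ says that every $g'_i$ belongs to $\C(g_1,\dots,g_{p+1})$ and vice versa, so \eqref{l_fibres} applies again.
\end{proof}

\begin{lemma}\label{l_finite}
If $U$ is a smooth quasi-projective variety then $q(U)$ is finite.
\end{lemma}
\begin{proof}
It suffices to treat the quotients of a given transcendence degree $p$. Apply \eqref{l_constructible} with $T$ a point. By Noetherian induction, it is enough to show that every irreducible locally closed subset $S\subset\mathcal{A}$ has a dense open subset on which $L_w$ is constant. We may assume that $\dim S>0$.

Suppose that $\mathcal{E}\cap(S\times S)$ is contained in a proper closed subset $\mathcal{F}$ of $S\times S$. Pick $(w,w')\notin\mathcal{F}$ and an irreducible curve $C\subset S$ through $w$ and $w'$. By \eqref{p_rigid}, applied to the normalisation of $C$, $\mathcal{E}$ contains a dense open subset of $C\times C$. But then $C\times C\subset\mathcal{F}$, a contradiction.

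Hence the constructible set $\mathcal{E}$ contains a dense open subset of $S\times S$. Its fibre over a general point $w_0\in S$ contains a dense open subset of $S$, and on this subset $L_w=L_{w_0}$.
\end{proof}

\begin{proof}[Proof of \eqref{t_main}]
Suppose that $\dim V>0$ and let $(Y,\Gamma)$ be a log smooth compactification of $V$. Then $K_Y+\Gamma$ is big, and $f$ is logarithmic by \eqref{l_orbifold}. So $f^*\C(V)$ is a quotient of general type, and \eqref{l_finite} applies.
\end{proof}

\begin{proof}[Proof of \eqref{t_family}]
Fix $p$. After stratifying $T$ we may assume that the hypotheses of \eqref{l_constructible} hold. Let $T_j\subset T$ be the set of closed points $t$ such that $U_t$ has at least $j$ quotients of general type of transcendence degree $p$. This is the image in $T$ of the set of $j$-tuples of points of $\mathcal{A}$, in the same fibre, no two of which are related by $\mathcal{E}$. So the sets $T_j$ are constructible, and they decrease with $j$.

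Suppose that none of them is empty. Their closures stabilise; let $T'$ be an irreducible component of the limit. Every $T_j$ contains a dense open subset of $T'$. As $\C$ is uncountable, there is a closed point $t$ which belongs to every $T_j$. This contradicts \eqref{l_finite}. Thus some $T_j$ is empty, and we sum the resulting bounds over $p$.
\end{proof}

\begin{proof}[Proof of \eqref{t_volume}]
Let $U=X_{\mathrm{reg}}\setminus\Supp\Delta$, and let $\phi\colon Z_t\rto X$ be given by (2) of \eqref{t_hmx}. Put $U'=Z_t\setminus B_t$ and identify $\C(U')$ with $\C(U)$.

A prime divisor on $U'$ is not $\phi$-exceptional and does not correspond to a component of $\Delta$. As $X$ is normal, it is a prime divisor on $U$. So every logarithmic map from $U$ is also logarithmic as a map from $U'$, and $q(U)\leq q(U')$. By \eqref{t_family}, $q(U')$ is bounded by a constant which depends only on $n$, $v$ and $I$.
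\end{proof}

\section{Targets of fixed volume}

\begin{lemma}\label{l_compare}
Let $(Y,\Gamma)$ and $(Z,\Theta)$ be projective log canonical pairs with rational coefficients and the same function field $L$. Suppose that $K_Y+\Gamma$ is ample and $R(Y,\Gamma)\subset R(Z,\Theta)$.
\begin{enumerate}
\item $a(Q,Y,\Gamma)\geq a(Q,Z,\Theta)$ for every divisor $Q$ of $L$.
\item If the two pairs have the same volume then $(Y,\Gamma)$ is the log canonical model of $(Z,\Theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $m$ sufficiently divisible, there is a section $\omega$ of $m(K_Y+\Gamma)$ which does not vanish along the centre of $Q$. Then \eqref{e_disc} gives
\[
m\cdot a(Q,Y,\Gamma)=\lambda_Q(\omega)\geq m\cdot a(Q,Z,\Theta),
\]
which is (1).

Let $W$ be a log resolution of $(Y,\Gamma)$ which admits a morphism $\mu\colon W\to Z$. Give each prime divisor $Q\subset W$ the coefficient
\[
\max\{0,\,1-a(Q,Y,\Gamma)\}
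\]
and call the resulting boundary $\Delta$. Then $(Y,\Gamma)$ is the log canonical model of $(W,\Delta)$, and $\mu_*\Delta\leq\Theta$ by (1). If the volumes agree, \eqref{l_same} implies that $Z\rto Y$ is the log canonical model of $(Z,\Theta)$.

Let $\Theta_Y$ be the pushforward of $\Theta$ to $Y$. Then $\Theta_Y\geq\Gamma$ by (1). The ample divisors $K_Y+\Theta_Y$ and $K_Y+\Gamma$ have the same top self-intersection, and their difference is effective. Therefore $\Theta_Y=\Gamma$.
\end{proof}

\begin{proof}[Proof of \eqref{t_targets}]
We may assume that $0,1\in I$. By \eqref{l_finite} we may fix the field $L=f^*\C(Y)$, and regard each target as a pair with function field $L$. Let $(Z,\Gamma_L)$ be the pair given by \eqref{l_base}, with $T$ a point, and let $B=\lceil\Gamma_L\rceil$. For every target $(Y,\Gamma)$, \eqref{l_pull} gives
\[
R(Y,\Gamma)\subset R(U,L)\subset R(Z,B).
\]
Thus $a(Q,Y,\Gamma)\geq a(Q,Z,B)$ for every $Q$, by \eqref{l_compare}. Note that $a(Q,Z,B)$ is a non-negative integer.

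Only finitely many prime divisors on $Y$ have log discrepancy zero with respect to $(Z,B)$. We may extract all of them by a sequence $Z_1\to Z$ of blow ups of strata. Let $B_1$ be the reduced total transform of $B$, so that $(Z_1,B_1)$ and $(Z,B)$ have the same log discrepancies. Define $0\leq\Delta_1\leq B_1$ as follows. A component of $B_1$ which is a divisor on $Y$ has the same coefficient as in $\Gamma$, and every other component of $B_1$ has coefficient one.

We claim that $R(Z_1,\Delta_1)=R(Y,\Gamma)$. Let $Q$ be a prime divisor on $Z_1$. Then
\[
a(Q,Z_1,\Delta_1)\leq a(Q,Y,\Gamma).
\]
Indeed, this holds by construction if $Q\subset B_1$, and otherwise the left hand side is $1=a(Q,Z,B)$. Now let $Q$ be a prime divisor on $Y$. Then
\[
a(Q,Y,\Gamma)\leq a(Q,Z_1,\Delta_1).
\]
Indeed, equality holds if $a(Q,Z,B)=0$, and otherwise the right hand side is at least $a(Q,Z,B)\geq1$. By \eqref{e_disc}, these two inequalities give the two inclusions, and the claim follows. In particular $(Z_1,\Delta_1)$ has volume $d$.

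Let $Z'\to Z$ be the model given by \eqref{l_onemodel}, which does not depend on the target. Let $B'$ be the reduced total transform of $B$ on $Z'$. Each target determines a divisor $0\leq\Theta\leq B'$, with coefficients in $I$, such that
\[
R(Y,\Gamma)=R(Z_1,\Delta_1)\subset R(Z',\Theta)\qquad\text{and}\qquad\vol(Z',K_{Z'}+\Theta)=d.
\]

Suppose that there are infinitely many targets. As $B'$ has finitely many components and $I$ is a DCC set, there are two distinct targets $(Y_1,\Gamma_1)$ and $(Y_2,\Gamma_2)$ whose divisors satisfy $\Theta_1\leq\Theta_2$. Both $R(Y_1,\Gamma_1)$ and $R(Y_2,\Gamma_2)$ are then contained in $R(Z',\Theta_2)$, and all three pairs have volume $d$. By \eqref{l_compare}, both targets are the log canonical model of $(Z',\Theta_2)$, a contradiction.
\end{proof}

\section{Local systems}

\begin{lemma}\label{l_descent}
Let $U_1\to U$ be a finite \'etale Galois cover with group $G$, and let $L_1$ be a quotient of general type of $U_1$ which is preserved by $G$.

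Then the field of invariants $L=L_1^G$ is a quotient of general type of $U$.
\end{lemma}
\begin{proof}
Let $p$ be the transcendence degree of $L_1$. The group $G$ acts on the graded ring $R(U_1,L_1)$, which is integral over its subring of invariants. By \eqref{c_criterion}, this subring has transcendence degree $p+1$, and it is enough to show that it is contained in $R(U,L)$.

As $\Omega^p_{L_1}=L_1\otimes_L\Omega^p_L$, an invariant element $\omega$ of degree $m$ belongs to $(\Omega^p_L)^{\otimes m}$. It is regular on $U$, since it is regular on the \'etale cover $U_1$. If $Q$ is a divisor of $L$, then applying \eqref{l_local} to a divisor of $\C(U_1)$ lying over $Q$ shows that $\lambda_Q(\omega)\geq0$. Applying \eqref{l_local} again, $\lambda_P(\omega)\geq0$ for every divisor $P$ of $\C(U)$. Thus $\omega\in R_m(U,L)$.
\end{proof}

A representation $\tau$ of $\pi_1(V)$ is \emph{big} if no $\tau$-finite subvariety of positive dimension passes through a very general point of $V$. We use the following result of Cadorel, Deng and Yamanoi, which combines the main theorem and Proposition 2.5 of \cite{CDY22}.

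\begin{theorem}\label{t_cdy}
Let $U$ be a smooth quasi-projective variety, and let $\rho$ be a Zariski dense representation of $\pi_1(U)$ in a non-trivial connected semisimple complex algebraic group.

Then there are a finite \'etale cover $U'\to U$, a proper birational morphism $U''\to U'$ and a dominant morphism $f\colon U''\to V$, where $U''$ and $V$ are smooth and quasi-projective, such that
\begin{enumerate}
\item the pullback of $\rho$ to $U''$ is $f^*\tau$, for a big representation $\tau$ of $\pi_1(V)$, and
\item $V$ is of log general type.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \eqref{c_local}]
If $\rho$ has finite image then $L_\rho=\C$. Otherwise we show that $L_\rho$ is a quotient of general type of $U$.

The Zariski closure of the image of $\rho$ becomes connected on a finite \'etale cover of $U$. Apply \eqref{t_cdy} to this cover, to get $U'\to U$ and $f\colon U''\to V$. Note that $\dim V>0$, as $\rho$ has infinite image. Let $U_1\to U$ be a finite \'etale Galois cover which dominates $U'$. Let $G$ be its group and let $\rho_1$ be the pullback of $\rho$. Let $L_1$ be the algebraic closure of $\C(V)$ in $\C(U_1)$.

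A dominant morphism of normal varieties induces a map of fundamental groups whose image has finite index, see \cite[2.10]{Kollar95}. So, under a morphism, a subvariety is finite for the pullback of a representation if and only if the closure of its image is finite for the representation. As $\tau$ is big, a subvariety through a very general point of $U_1$ is $\rho_1$-finite if and only if the rational map $U_1\rto V$ is constant on it. Hence $L_{\rho_1}=L_1$. In particular $L_1$ is preserved by $G$. The $\rho$-finite subvarieties of $U$ are the images of the $\rho_1$-finite subvarieties of $U_1$, and so $L_\rho=L_1^G$.

Every prime divisor on $U_1$ lies, with multiplicity one, over a prime divisor on $U'$, and this is also a divisor on $U''$. So \eqref{l_orbifold} implies that the map from $U_1$ to a log smooth compactification of $V$ is logarithmic. Thus $\C(V)$ is a quotient of general type of $U_1$. As
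\[
R(U_1,\C(V))\subset R(U_1,L_1),
\]
so is $L_1$, by \eqref{c_criterion}. Now apply \eqref{l_descent}.
\end{proof}

\begin{proof}[Proof of \eqref{c_period}]
Let $\rho$ be the monodromy representation of the variation. The identity component of the Zariski closure of its image is semisimple, see \cite[4.2.9]{Deligne71} and \cite[\S7]{Schmid73}.

If the period map is constant on a subvariety, then the monodromy along its normalisation lies in the intersection of a discrete group with a compact group, and so the subvariety is $\rho$-finite. Conversely, if a subvariety is $\rho$-finite, then the local system is trivial on a finite \'etale cover of a resolution. The period map is then constant on it, by the theorem of the fixed part \cite[7.22]{Schmid73}. So the field attached to the variation is $L_\rho$, and we are done by \eqref{c_local}.
\end{proof}

\end{document}
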